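\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\ints}{\mathbb{Z}}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Db}{\overline{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{The hole probability of the cut-off Gaussian Free Field\\ to third order}
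\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\phi_L$ be the Gaussian Free Field of a closed surface $\Sigma$, truncated at the eigenvalue $L$, and let $D\subset\Sigma$ be a smooth open set. Rivera showed that the logarithm of the probability that $\phi_L>0$ on $D$ is equivalent to a multiple of $\capa(D)\ln^2L$. We compute this logarithm up to an error $o(\ln L)$. The term of order $\ln L\ln\ln L$ is explicit and depends on the area of $D$. The term of order $\ln L$ is given by the entropy of the equilibrium measure and two universal constants. We also find the average height of the conditioned field up to $o(1)$. The expansion extends to surfaces with boundary and to the discrete Gaussian Free Field, for which only the order of magnitude of the second term was known.
\end{abstract}

\tableofcontents

\section{Introduction}
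\subsection{Setting and main results}

Let $(\Sigma,g)$ be a closed connected riemannian surface, with laplacian $\Delta=d^*d$, eigenvalues $\lambda_n$ and orthonormal eigenfunctions $\psi_n$. Given independent standard gaussians $\xi_n$, \textbf{the cut-off Gaussian Free Field} (CGFF) is
\[ \phi_L=\sum_{0<\lambda_n\leq L}\frac{\xi_n}{\sqrt{\lambda_n}}\psi_n. \]
Fix a non-empty open set $D$ with smooth boundary such that $\Db\neq\Sigma$, and let $\Omega_L^+$ be the event that $\phi_L>0$ on $D$. Let $\capa(D)$ be the infimum of $\frac12\int|\nabla h|^2$ over smooth $h$ of mean zero with $h\geq1$ on $D$. With $\ell=\ln\sqrt L$, the main theorem of \cite{riv} reads
\[ \ln\prob(\Omega_L^+)=-\frac2\pi\capa(D)\,\ell^2\,(1+o(1)). \]

The next terms involve \textbf{the equilibrium measure} of $D$. Write $dV$ and $|\cdot|$ for area and $ds$ for length. Let $u$ solve $\Delta u=-1/|\Sigma|$ outside $\Db$ with $u=0$ on $\partial D$, and let $\sigma_D=|\nabla u|$ on $\partial D$. The equilibrium measure is the probability measure
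\[ \mu_D=|\Sigma|^{-1}\mathbf 1_D\,dV+\sigma_D\,ds. \]

\begin{thm}\label{mainthm}
There are real constants $a_1,a_2$, independent of $\Sigma$, $g$ and $D$, such that as $L\to\infty$,
\[ \ln\prob(\Omega_L^+)=-\frac2\pi\capa(D)\Big(\ell-\Big(\frac{11}{8}-\frac\theta2\Big)\ln\ell-I(D)+\theta a_1+(1-\theta)a_2+o(1)\Big)^2, \]
where $\theta=|D|/|\Sigma|$ and
\[ I(D)=\Big(1-\frac\theta2\Big)\ln\capa(D)-\frac\theta2\ln|\Sigma|+\int_{\partial D}\sigma_D\ln\sigma_D\,ds. \]
\end{thm}

The same analysis gives the height at which the conditioned field settles.

\begin{thm}\label{repthm}
Let $\mathfrak h_L=2\ell-\frac74\ln\ell-\ln\big(\capa(D)/|\Sigma|\big)+2a_1-1$. For each continuous $f$ on $\Db$ and each $\eps>0$ there is $c>0$ such that, for $L$ large enough,
\[ \prob\Big(\Big|\int_Df\,\big(\sqrt{2\pi}\,\phi_L-\mathfrak h_L\big)\,dV\Big|>\eps\ \Big|\ \Omega_L^+\Big)\leq e^{-c\ell}. \]
\end{thm}

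The unconditioned maximum of $\sqrt{2\pi}\,\phi_L$ is $2\ell-\frac34\ln\ell+O(1)$, so the lift falls short of it by $\ln\ell+O(1)$.

The question originates with the discrete Gaussian Free Field (DGFF) with zero boundary values. There the leading term is due to Bolthausen, Deuschel and Giacomin \cite{bdg}. The sharpest planar result we know of is that of Fels, Louidor and Wu \cite{flw}. In our notation, with $\ell=\ln N$ and up to replacing the capacity by its lattice version, they prove that the logarithm of the hole probability is $-\frac2\pi\capa(D)(\ell-t_N\ln\ell)^2$, where $t_N$ stays between two constants larger than $3/8$. For smooth $D$ we show that $t_N\to11/8$, and we obtain the following term as well.

In the presence of a boundary, $\capa(D)=\frac12\int|\nabla h|^2$, where $h$ equals $1$ on $\Db$, vanishes on $\partial\Sigma$ and is harmonic elsewhere. We then set $\sigma_D=|\nabla h|/(2\capa(D))$ on $\partial D$ and $\mu_D=\sigma_D\,ds$, with the convention $0\ln0=0$.

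\begin{thm}\label{bdthm}
Let $D$ be a non-empty open set with smooth boundary whose closure lies in the interior of $\Sigma$. Consider one of the following events.
\begin{enumerate}
\item $\Sigma$ is a compact connected surface with smooth non-empty boundary, $\ell=\ln\sqrt L$, and $\Omega^+$ is the event that the Dirichlet CGFF is positive on $D$.
\item $\Sigma$ is the closure of a bounded Lipschitz domain $U\subset\reals^2$, $\ell=\ln N$, and $\Omega^+$ is the event that the DGFF on $NU\cap\ints^2$ is positive on $ND\cap\ints^2$.
\end{enumerate}
Then
\[ \ln\prob(\Omega^+)=-\frac2\pi\capa(D)\Big(\ell-\frac{11}8\ln\ell-\ln\capa(D)-\int_{\partial D}\sigma_D\ln\sigma_D\,ds+a+o(1)\Big)^2, \]
where $a=a_2$ in the first case and $a$ is another absolute constant in the second.
\end{thm}

An expansion of this precision was known for the free field on a tree \cite{fhl}. For leading order results on stationary fields, see \cite{ffm}. Our constants are given by limits (Theorem \ref{freethm}) and we do not compute them. We obtain no rate for the $o(1)$, and we do not determine the height inside $D$ when $\Sigma$ has a boundary.

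The general result behind Theorems \ref{mainthm}--\ref{bdthm} is Theorem \ref{freethm}. Section \ref{sect_max} gives a first estimate on the maximum and section \ref{sect_hole} contains the main argument. Its hypotheses are checked for the CGFF in section \ref{sect_cov} and for the models of Theorem \ref{bdthm} in section \ref{sect_bd}. The appendix treats a correlation inequality and the equilibrium measure.

\subsection{Comparison with the discrete setting}

As in \cite{flw}, we begin by splitting off the component of the field along the equilibrium potential. What is left is a left tail estimate for the maximum of the field minus its $\mu_D$-average. In \cite{flw}, building on \cite{ding}, this tail is shown to be doubly exponential, with different exponents in the two bounds. We work instead with its Laplace transform, which is \textbf{the free energy} of a field pressed against a wall by the force $\beta\mu_D$, with $\beta$ of order $\ell$. Related quantities for multiplicative chaos appear in \cite{lrv,bow}.

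Here is the heuristic picture. The force confines the field at the scale $r$ where a disk carries a force of order one. This is $r\approx\ell^{-1/2}$ inside $D$ and $r\approx\ell^{-1}$ along $\partial D$. Only the oscillations below that scale need room, which lowers $\sqrt{2\pi}\,\phi_L$ by $2\ln(1/r)$. The two regions carry the fractions $\theta$ and $1-\theta$ of the force, whence the coefficient $\frac38+\frac\theta2+(1-\theta)$.

For the proof we cut $D$ into \textbf{cells} carrying a force $K$ and show that the free energy is additive up to $o(K)$ per cell. The scheme resembles the screening procedure for Coulomb gases \cite{ls}. Its core is Lemma \ref{cell}, which says that a cell can be pushed towards the wall almost optimally by a bounded function supported in that cell.

\begin{center}
\begin{tabular}{|p{3.2cm}|p{4.4cm}|p{5.4cm}|}
\hline
\textbf{Step} & \textbf{Leading order} \cite{riv} & \textbf{This paper}\\ \hline
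Maximum & first order & convergence in law on a cell\\ \hline
Lower bound & one barrier & one barrier per cell, correlation inequality\\ \hline
Upper bound & two-scale decomposition & approximate Markov property, convexity\\ \hline
\end{tabular}
\end{center}

\subsection{Notation and standing hypotheses}

Let $G$ be $2\pi$ times the Green function of $\Sigma$, with zero mean or with Dirichlet conditions. If $d$ is the distance, $G+\ln d$ is continuous across the diagonal. The free field $\Phi$ with covariance $G$ has Cameron--Martin norm $\|f\|_\nabla^2=\frac1{2\pi}\int|\nabla f|^2$. We write $\la f,\nu\ra=\int f\,d\nu$, $|\nu|$ for the mass of a positive measure, $\disk(x,s)$ for a disk, and
\[ \ell=\ln N,\qquad m_t=2\ln t-\tfrac34\ln\ln t. \]

Fix a compact neighborhood $O$ of $\Db$ in the interior of $\Sigma$. We consider fields $X=X_N=\sum_{j\leq J}\xi_jf_j$ on $O$, where $J$ and the continuous functions $f_j$ depend on $N$. The main example is $X=\sqrt{2\pi}\,\phi_L$ with $N=\sqrt L$. We assume that the covariance $C_N$ satisfies, for some $\alpha\in(0,\frac12]$,
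\begin{itemize}
\item[(H1)] $|C_N(x,y)-G(x,y)|\leq C(Nd(x,y))^{-\alpha}$,
\item[(H2)] $|C_N(x,x)-\ell|\leq C$ and $\esp(X(x)-X(y))^2\leq CN^2d(x,y)^2$.
\end{itemize}
Two consequences are
\begin{gather}
C_N(x,y)=-\ln\max(d(x,y),N^{-1})+O(1),\label{logcov}\\
\sup_O|C_N\omega-G\omega|\leq N^{-c}\quad\text{if $|\omega|(\disk(x,s))\leq\ell^Cs$ for all $x,s$}.\label{tame}
\end{gather}

For a positive measure $\nu$ on a compact set $A\subset O$, put
\[ F_{A,\nu}(f)=\int\big(\sup_Af-f\big)\,d\nu,\qquad\cE(A,\nu)=-\ln\esp\,e^{-F_{A,\nu}(X)}. \]
The functional $F_{A,\nu}$ is non-negative, convex, unchanged by adding constants, and $2|\nu|$-Lipschitz for the uniform norm. It is linear in $\nu$, so $\cE(A,\nu)$ is concave in $\nu$ by H\"older's inequality.

\textbf{A cell of size $r$} is a chart $\Theta:[-2,2]^2\to O$, depending on $N$, such that $r^{-2}\Theta^*g$ tends to the euclidean metric in $C^\infty$. We require $r\to0$ and $r\geq\ell^{-C}$, so that $m_{Nr}=m_N+2\ln r+o(1)$. We refer to the cell by $B=\Theta([0,1]^2)$. It has one of two types $\tau$.
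\begin{itemize}
\item If $\tau=1$, then $\mu_B$ is the image of area on $[0,1]^2$ and $B^*=B$.
\item If $\tau=2$, then $\mu_B$ is the image of length on $[0,1]\times\{0\}$ and $B^*=\Theta([0,1]\times[-1,1])$.
\end{itemize}
Set $T_B=F_{B,\mu_B}$. Our last assumption is
\begin{itemize}
\item[(H3)] there are laws $\Lambda_1,\Lambda_2$ such that $T_B(X)-m_{Nr}$ converges in law to $\Lambda_\tau$ for every cell of type $\tau$.
\end{itemize}
An asymptotic statement valid for every cell holds uniformly over a family of cells, since it applies to the worst member.

Throughout, $K$ is a large integer which stays fixed as $N\to\infty$. Constants $c,C$ depend on neither $N$ nor $K$, and inequalities are asserted for $N$ large enough depending on $K$.

\section{The maximum of the field}\label{sect_max}

This section gives a bound on the free energy which is sharp up to a constant per unit of mass.

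\begin{prop}\label{crude}
Let $A$ be $\Db$ or a cell. Let $r\to0$ with $r\geq\ell^{-C}$, and with $r$ at most the size of $A$ if $A$ is a cell. If $\nu(\disk(x,s))\leq s/r$ for all $x$ and all $s\leq r$, then
\[ \cE(A,\nu)\geq|\nu|(m_{Nr}-C)-o(1). \]
\end{prop}

We need two tools. The first is Theorem 1.1 of \cite{acosta}.

\begin{thm}[Acosta]\label{tight}
Let $Z$ be a continuous centered gaussian field on $[0,1]^2$ such that $|\Cov(Z(x),Z(y))+\ln\max(|x-y|,1/M)|\leq C_0$, and $\esp(Z(x)-Z(y))^2\leq C_0M|x-y|$ when $|x-y|\leq1/M$. For $M$ large, $\prob(|\sup Z-m_M|\geq t)\leq Ce^{-ct}$, where $c$ and $C$ depend only on $C_0$.
\end{thm}

By \eqref{logcov} and (H2), this applies with $M=Nr$ to $X-\la X,\omega\ra$ on a coordinate square of side $r$. Here $\omega$ is any probability measure carried within distance $Cr$ of the square and such that $\omega(\disk(x,s))\leq Cs/r$.

The second tool replaces the Markov property. Fix a smooth domain $S\subset(-2,2)^2$ and an open subset $S'$ at distance $\delta>0$ from $\partial S$. Let $\Theta_1,\dots,\Theta_n$ be cells such that the sets $S_i=\Theta_i(S)$ are disjoint. Let $\cH_i$ denote harmonic extension from $\partial S_i$, and put
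\[ W_i=X-\cH_iX,\qquad[y]_i^2=\int_{\Theta_i(S')}|\nabla y|^2\,dV. \]
Let $\varphi$ be equal to $\cH_i\Phi$ on each $S_i$. Let $\widetilde W_i$ be copies of the $W_i$, independent of each other and of $\varphi$.

\begin{lm}\label{markov}
\begin{enumerate}
\item Let $F_i=F_{A_i,\nu_i}$ with $A_i\subset\Theta_i(S')$ and $\sum|\nu_i|\leq\ell^C$. Uniformly over $\ell^C$-Lipschitz functions $y$,
\[ \esp\,e^{-\sum F_i(X+y)}=(1+o(1))\,\esp\,e^{-\sum F_i(\widetilde W_i+\varphi+y)}. \]
\item On $S'$ we have $\esp|\nabla(\varphi\circ\Theta_i)|^2\leq C\delta^{-2}$. Moreover $\sum[\varphi]_i^2$ is a quadratic form in standard gaussians with eigenvalues at most $2\pi$, and
\[ \esp\exp\Big(\frac1{8\pi}\sum[\varphi]_i^2\Big)\leq e^{Cn\delta^{-2}}. \]
\end{enumerate}
\end{lm}

\begin{proof}[Proof of Proposition \ref{crude}]
Let $\eta>0$ be a small constant and $(x_i)$ a maximal $\eta r$-separated subset of $A$. Put $A_i=A\cap\overline\disk(x_i,\eta r)$ and $S_i=\disk(x_i,2\eta r)$. Write $\nu=\sum\nu_i$ with $\nu_i$ carried by $A_i$, so that $|\nu_i|\leq\eta$ and $F_{A,\nu}\geq\sum F_i$. The indices split into $p$ classes within which the $S_i$ are disjoint, where $p$ does not depend on $\eta$. By H\"older's inequality it is enough to bound $\esp e^{-p\sum F_i(X)}$ for one class.

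We apply Lemma \ref{markov} and use $F_i(\widetilde W_i+\varphi)\geq F_i(\widetilde W_i)-C|\nu_i|[\varphi]_i$. The variable $\sum|\nu_i|[\varphi]_i$ has mean at most $C\sum|\nu_i|$, and its Lipschitz constant is at most $C(\sum|\nu_i|^2)^{1/2}$. By gaussian concentration it contributes a factor at most $\exp(C\sum|\nu_i|)$.

The set $A_i$ contains a square of side $c\eta r$ on which Theorem \ref{tight} applies to $W_i$, with constants independent of $\eta$. So for $\eta$ small,
\[ \ln\esp\,e^{-2p|\nu_i|\sup_{A_i}W_i}\leq-2p|\nu_i|(m_{Nr}-C). \]
By \eqref{logcov} and the hypothesis on $\nu$, the variance of $\la W_i,\nu_i\ra$ is at most $C|\nu_i|$. The Cauchy--Schwarz inequality gives $\ln\esp e^{-pF_i(W_i)}\leq-p|\nu_i|(m_{Nr}-C)$, and we sum over $i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{markov}]
Since $F_i$ ignores constants, we replace both fields on $A_i$ by their increments from a base point. Let $\omega_x$ be the harmonic measure of $S_i$ seen from $x\in A_i$. The function $G(\delta_x-\omega_x)$ is constant outside $S_i$. Hence, with $G$ in place of $C_N$, the $W_i$ would be uncorrelated with each other and with the increments of every $\cH_jX$, and these increments would be distributed as those of $\varphi$. Each covariance in question involves either a harmonic measure or two points at distance at least $\ell^{-C}$. By \eqref{tame} and (H1), the covariances of the two fields therefore differ by at most $\eps=N^{-c}$.

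Both fields are $CN$-Lipschitz in $L^2(\prob)$. By the Dudley and Borell inequalities, their oscillation at distance $N^{-3}$ is below $N^{-1}$ outside an event of probability $e^{-N}$. Both expectations are at least $e^{-\ell^C}$ by Jensen's inequality. We may thus replace each $A_i$ by an $N^{-3}$-net and project $\nu_i$ onto it.

Next replace each maximum by $t^{-1}\ln\sum e^{t(\cdot)}$, with $t=\eps^{-1/2}$. This changes $\sum F_i$ by $o(1)$. The new function $\widetilde F$ satisfies $\sum_u|\partial_u\widetilde F|\leq\ell^C$ and $\sum_{u,v}|\partial_{uv}\widetilde F|\leq t\ell^C$. Along the usual gaussian interpolation between the two fields, the derivative of $\ln\esp e^{-\widetilde F}$ is at most $\eps t\ell^C=o(1)$ in absolute value. This proves the first point.

Harmonic extension decreases the Dirichlet energy, so $\sum\int_{S_i}|\nabla\cH_if|^2\leq2\pi\|f\|_\nabla^2$. This bounds the eigenvalues. Together with the interior gradient estimate, it also bounds $\esp|\nabla(\varphi\circ\Theta_i)|^2$, hence the trace. Finally $\esp e^{a\xi^2}\leq e^{2a}$ for $0\leq a\leq1/4$.
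\end{proof}

\section{The hole probability}\label{sect_hole}

\subsection{Reduction to a free energy}

Let $\Gamma$ be a non-empty union of components of $\partial D$ and $\sigma$ a positive continuous function on $\Gamma$. Let $\rho$ be a continuous function on $\Db$ which is either positive or identically zero. For $c\ell\leq\beta\leq C\ell$, set
\begin{equation}\label{nu}
\nu=\beta\,(\rho\,dV+\sigma\,ds).
\end{equation}

\begin{thm}\label{freethm}
Assume (H1)--(H3). For $\tau=1,2$ the numbers
\[ c_\tau(K)=\tau\ln K-\frac1K\ln\int e^{-Kt}\,d\Lambda_\tau(t) \]
have a finite limit $c_\tau$ as $K\to\infty$, and
\[ \cE(\Db,\nu)=\beta\int_D\rho\,\big(m_N+c_1-\ln(\beta\rho)\big)\,dV+\beta\int_\Gamma\sigma\,\big(m_N+c_2-2\ln(\beta\sigma)\big)\,ds+o(\ell). \]
\end{thm}

We first deduce the main results. The hypotheses are checked for the CGFF in Proposition \ref{cgff}.

\begin{proof}[Proof of Theorems \ref{mainthm} and \ref{repthm}]
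Write $\mu=\mu_D$, $m=m_N$, $\gamma=\pi/\capa(D)$ and $\beta=m/\gamma$. By section \ref{sect_eq}, $\beta\mu$ has the form \eqref{nu} and $G\mu=\gamma$ on $\Db$. Let $\zeta=\la X,\mu\ra$. By \eqref{tame}, $\zeta$ has variance $\gamma+O(N^{-c})$, and on $\Db$
\[ X=X'+(1+O(N^{-c}))\zeta,\qquad X'\text{ independent of }\zeta,\qquad\la X',\mu\ra=0. \]
In particular $\sup_{\Db}X$ has no atom at $0$. By symmetry we may study $\Omega=\{X\leq0\text{ on }\Db\}$. Put $T=\sup_{\Db}X'=F_{\Db,\mu}(X')$. The event $|\zeta|>\ell^2$ has probability at most $e^{-c\ell^4}$, which is negligible here. So replacing $X$ by $X'$ changes the free energies below by $o(1)$.

For $|z|\leq\ell^2$ the density of $\zeta$ at $z$ is at most $Ce^{-z^2/2\gamma}\leq Ce^{m^2/2\gamma+\beta z}$. Hence, for every $\nu$ of the form \eqref{nu},
\begin{equation}\label{tilt}
\esp\big[e^{\la X,\nu-\beta\mu\ra};\Omega,|\zeta|\leq\ell^2\big]\leq Ce^{m^2/2\gamma}\,\esp\int_{-\infty}^{-T+1/\ell}e^{\la X'+z,\nu\ra}dz\leq Ce^{m^2/2\gamma-\cE(\Db,\nu)}.
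\end{equation}
Conversely, Theorem \ref{freethm} gives $\ln\esp e^{-j\beta(T-m)}=j(2-\theta)\beta\ln\beta+O(\ell)$ for $j=1,2$. By Markov's inequality, the event $|T-m|\leq C\ln\ell$ carries at least half of $\esp e^{-\beta T}$. On this event $T^2=2mT-m^2+O(\ln^2\ell)$. The gaussian tail of $\zeta$ then yields
\[ \prob(\Omega)\geq\exp\big(m^2/2\gamma-C\ln^2\ell\big)\,\esp e^{-\beta T}. \]
Together with \eqref{tilt} for $\nu=\beta\mu$, this gives
\begin{equation}\label{reduc}
\ln\prob(\Omega)=\frac{m^2}{2\gamma}-\cE(\Db,\beta\mu)+O(\ln^2\ell).
\end{equation}
By Theorem \ref{freethm}, $\cE(\Db,\beta\mu)=\beta(m-E+o(1))$ with
\[ E=(2-\theta)\ln\beta-\theta\ln|\Sigma|+2\int\sigma_D\ln\sigma_D\,ds-\theta c_1-(1-\theta)c_2. \]
Thus $\ln\prob(\Omega)=-(m-E+o(1))^2/2\gamma$. Since $\ln\beta=\ln(\frac2\pi\ell\capa(D))+o(1)$, this is Theorem \ref{mainthm} with $a_\tau=\frac12(c_\tau-\tau\ln\frac2\pi)$.

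Now take $\nu=\beta\mu+t\beta f\mathbf 1_D\,dV$ with $|t|$ small, and note that $\mathfrak h_L=m+c_1-1-\ln(\beta/|\Sigma|)+o(1)$. By \eqref{tilt}, \eqref{reduc} and Theorem \ref{freethm},
\[ \ln\esp\Big[e^{t\beta\int_Df(X+\mathfrak h_L)dV};|\zeta|\leq\ell^2\ \Big|\ \Omega\Big]\leq Ct^2\beta+o(\ell). \]
Markov's inequality with both signs of $t$ gives Theorem \ref{repthm}.
\end{proof}

\subsection{The cell decomposition}\label{sect_cells}

For a cell $B$ of size $r$ write $\cE_B=\cE(B,K\mu_B)$. Let $\omega$ be $\mu_B$, or the normalized area of a subsquare of side $K^{-2}$ in the chart. Jensen's inequality with Theorem \ref{tight}, and Proposition \ref{crude} at scale $rK^{-3}$, give
\begin{equation}\label{apriori}
\cE_B\leq K(m_{Nr}+C),\qquad\cE(B,jK\omega)\geq jK(m_{Nr}-C\ln K)\quad(j=1,2).
\end{equation}

Let $\nu$ be as in \eqref{nu} and put $\delta=K^{-1/40}$. We choose cells $B_1,\dots,B_n$ as follows.
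\begin{itemize}
\item Along $\Gamma$ we line up cells of type 2 in Fermi coordinates, so that $B_i=B_i^*\cap\Db$. Their sizes satisfy $\beta\sigma(x_i)r_i=K$, where $x_i$ is a corner, and they are separated by gaps $3\delta r_i$.
\item If $\rho>0$, we cut the points of $D$ at distance at least $\ell^{-1/4}$ from $\partial D$ into patches of diameter $O(\ell^{-1/4})$ and total perimeter $O(\ell^{1/4})$. In normal coordinates we fill each patch with a grid of cells of type 1, again with gaps $3\delta r_i$. Their sizes satisfy $\beta\rho(x_i)r_i^2=K$, where $x_i$ is a point chosen in the patch.
\end{itemize}
The $\delta$-neighborhoods of the $B_i^*$, measured in the charts, are disjoint, and $n\leq C\beta/K$. The measure $\nu^0=K\sum\mu_{B_i}$ satisfies $\nu^0\leq(1+o(1))\nu$, and $\nu-\nu^0$ has total variation at most $C\delta\beta$.

Put $\bar m_\tau=m_N-\tau\ln\beta$. For the measures considered below, let $\cR(\omega)$ be $\bar m_1$ times the mass of the area part of $\omega$ plus $\bar m_2$ times the mass of its length part. Define \textbf{the additivity defect}
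\[ \mathfrak d=\cE(\Db,\nu)-\sum_i\cE_{B_i}-\cR(\nu-\nu^0). \]

\begin{prop}\label{low}
We have $\mathfrak d\leq C\beta K^{-1/50}$.
\end{prop}
\begin{prop}\label{up}
We have $\mathfrak d\geq-C\beta K^{-1/50}$.
\end{prop}

By \eqref{reduc}, these correspond to the lower and the upper bound on the hole probability.

\begin{proof}[Proof of Theorem \ref{freethm}]
By \eqref{apriori}, the variables $e^{-K(T_B(X)-m_{Nr})}$ are bounded in $L^2$. So (H3) gives
\[ \cE_{B_i}=Km_{Nr_i}+K(c_\tau(K)-\tau\ln K)+o(1),\qquad c_\tau(K)=O(\ln K). \]
Up to $o(1)$, the difference $\cE_{B_i}-K\bar m_\tau$ thus equals $K(c_1(K)-\ln\rho(x_i))$ for type 1 and $K(c_2(K)-2\ln\sigma(x_i))$ for type 2. Summing and using the two propositions,
\[ \limsup_{N\to\infty}\Big|\frac{\cE(\Db,\nu)-\cR(\nu)}\beta-\int_D\rho\,(c_1(K)-\ln\rho)\,dV-\int_\Gamma\sigma\,(c_2(K)-2\ln\sigma)\,ds\Big|\leq CK^{-1/50}. \]
The first term does not depend on $K$. The case $\rho=0$ shows that $c_2(K)$ is a Cauchy sequence, and the case $\rho>0$ then shows the same for $c_1(K)$. It remains to let $K\to\infty$.
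\end{proof}

Both propositions rest on the next three lemmas. We identify events with subsets of $\reals^J$. \textbf{The centered cost} of a closed convex event $\cA$ is
\[ \cV(\cA)=\sup_{a\in\reals^J}\ -\ln\esp\big[\mathbf 1_\cA\,e^{a\cdot\xi}\big]. \]
It decreases when $\cA$ grows.

\begin{lm}\label{corr}
\begin{enumerate}
\item $\cV(\cA_1\cap\cA_2)\leq\cV(\cA_1)+\cV(\cA_2)$.
\item If $\cA$ is symmetric, then $\cV(\cA)=-\ln\prob(\cA)$.
\item If $v=\esp[\xi\,|\,\cA]$, then $\cV(\cA-v)\leq-\ln\prob(\cA)-\frac12|v|^2$.
\item If $T:\reals^J\to\reals$ is convex, then $(u,v)\mapsto\cV(\{T\leq u\}-v)$ is convex and lower semicontinuous.
\end{enumerate}
\end{lm}

\begin{lm}\label{shift}
Let $F=F_{A,\nu}$ with $|\nu|\leq\ell^C$ and let $y$ be continuous on $A$. Let $f$ be smooth and constant outside $O$, with $\|f\|_{C^2}\leq\ell^C$. Suppose that $F(X+y+f)\leq t+Y$ on a closed convex event $\cA$, where $t\in\reals$ and $Y$ is linear in $\xi$. Then
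\[ -\ln\esp\,e^{-F(X+y)}\leq t+\tfrac12\|f\|_\nabla^2+\cV(\cA)+o(1). \]
\end{lm}

\begin{lm}\label{cell}
Let $B$ be a cell of size $r$ and let $\frac12\ln K\leq m'-m_{Nr}\leq2\ln K$. There is a smooth function $k$, supported in the interior of $B^*$, with $0\leq k\leq C\ln K$ and $\|k\circ\Theta\|_{C^2}\leq\ell$, such that the event
\[ \cB=\{X-\la X,\mu_B\ra+k\leq m'+1/K\text{ on }B\} \]
satisfies
\[ \cV(\cB)+\tfrac12\|k\|_\nabla^2+K\big(m'-\la k,\mu_B\ra\big)\leq\cE_B+K^{4/5}. \]
\end{lm}

Lemma \ref{corr} is proved in the appendix and Lemma \ref{cell} in section \ref{sect_cell}.

\begin{proof}[Proof of Lemma \ref{shift}]
Let $\omega=\frac1{2\pi}\Delta f\,dV$ and $v_j=\la f_j,\omega\ra$. Translating $\xi$ by $v$ adds $C_N\omega$ to $X$. By \eqref{tame}, $C_N\omega-f$ is constant up to $O(N^{-c})$, and $|v|^2=\|f\|_\nabla^2+o(1)$. Therefore
\[ \esp\,e^{-F(X+y)}=e^{-|v|^2/2}\,\esp\,e^{-F(X+y+C_N\omega)-v\cdot\xi}\geq e^{-|v|^2/2-t-o(1)}\,\esp\big[\mathbf 1_\cA e^{-Y-v\cdot\xi}\big].\qedhere \]
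\end{proof}

\subsection{The lower bound}

We push the field away from the wall by a profile $b$ adapted to the local scale, and then bring each cell back with Lemma \ref{cell}.

\begin{proof}[Proof of Proposition \ref{low}]
Let $r_-=CK/\beta$, with $C$ so large that the sets $B_i^*$ of type 2 lie within distance $r_-$ of $\Gamma$. Let $r_+=(K/\beta)^{1/2}$ if $\rho>0$, and let $r_+$ be a small constant otherwise. Choose a smooth non-decreasing function $R$ of $d(x,\Gamma)$ which equals $r_-$ at distance at most $r_-$, equals $r_+$ at distance at least $r_+$, and is comparable to the distance in between. We can require $|\nabla R|\leq C$ and $|\nabla^2R|\leq C/R$. Put
\[ b=m_N+2\ln R+\ln K,\qquad\text{so that}\qquad\|b\|_\nabla^2\leq C/r_-\leq C\beta/K. \]
On $B_i^*$ the function $b$ is a constant $m_i'=m_{Nr_i}+\ln K+O(1)$. Let $k_i$ and $\cB_i$ be given by Lemma \ref{cell} for this value, and set $f=-b+\sum k_i$. Then $\|f\|_\nabla^2=\|b\|_\nabla^2+\sum\|k_i\|_\nabla^2$.

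Cover $\Db$ by disks $U_j=\disk(z_j,cR(z_j))$ with $z_j\in\Db$. Counting by dyadic distance to $\Gamma$, we need at most $C(r_+^{-2}+r_-^{-1})\leq C\beta/K$ of them. Let $\omega_j$ be the normalized area of $U_j$. By Theorem \ref{tight}, the symmetric convex event
\[ \mathcal U_j=\{|X-\la X,\omega_j\ra|\leq b-1\text{ on }U_j\} \]
has probability at least $1/2$.

Let $Z$ be the vector of all the averages $\la X,\omega_j\ra$ and $\la X,\mu_{B_i}\ra$. Its dimension is $n'\leq C\beta/K$. We claim that $\mathcal P=\{\|Z\|_\infty\leq1/K\}$ satisfies
\begin{equation}\label{pin}
\prob(\mathcal P)\geq(c/K)^{n'}\ell^{-C}.
\end{equation}
By Anderson's inequality, adding an independent standard gaussian vector to $Z$ decreases this probability. The sum has a covariance $M\geq\mathrm{Id}$, so its density on the cube is at least $c^{n'}(\det M)^{-1/2}$. Join two indices when the corresponding disks or cells meet, and choose a spanning tree in each of the $O(1)$ components of this graph. By \eqref{logcov}, differences along edges have variance $O(1)$ and the roots have variance $O(\ell)$. Passing to these variables preserves the determinant, so Hadamard's inequality gives $\det M\leq C^{n'}\ell^C$. This proves \eqref{pin}.

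On $\cA=\mathcal P\cap\bigcap\mathcal U_j\cap\bigcap\cB_i$ we have $X+f\leq2/K$ on $\Db$. Indeed, this follows from $\cB_i$ and $\mathcal P$ on $B_i$, and from the $\mathcal U_j$ and $\mathcal P$ elsewhere. Hence on $\cA$
\[ F_{\Db,\nu}(X+f)\leq2|\nu|/K-\la f,\nu\ra-\la X,\nu\ra. \]
By Lemma \ref{corr}, $\cV(\cA)\leq\sum\cV(\cB_i)+C\beta K^{-1}\ln K$. Also $\la k_i,\nu\ra\geq K\la k_i,\mu_{B_i}\ra-o(1)$ and $\la b,\nu^0\ra=K\sum m_i'$. Lemmas \ref{shift} and \ref{cell} now give
\[ \cE(\Db,\nu)\leq\sum_i\cE_{B_i}+\la b,\nu-\nu^0\ra+C\beta K^{-1/5}. \]
On $\Gamma$ we have $b=\bar m_2+O(\ln K)$. If $\rho>0$, then $b\leq\bar m_1+C\ln K$ everywhere and $b=\bar m_1+O(\ln K)$ on the cells of type 1. Outside those cells the area part of $\nu-\nu^0$ is positive. So $\la b,\nu-\nu^0\ra\leq\cR(\nu-\nu^0)+C\delta\beta\ln K$, which finishes the proof.
\end{proof}

\subsection{The upper bound}

We use Lemma \ref{markov} for each cell with the following choices, made in the chart. The set $S'$ is the $\delta/2$-neighborhood of $B^*$, and $S$ is a smooth domain between its $3\delta/4$- and $\delta$-neighborhoods. The next lemma says that a cell gains little from harmonic boundary data.

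\begin{lm}\label{screen}
For $y$ harmonic in $\Theta(S')$, let $\cE^W(y)=-\ln\esp e^{-KT_B(W+y)}$. Then
\[ \cE^W(y)\geq\cE_B-CK^{9/10}-\frac1{8\pi}[y]^2. \]
\end{lm}

\begin{proof}[Proof of Proposition \ref{up}]
We have $F_{\Db,\nu^0}\geq K\sum T_{B_i}$. Conditioning on $\varphi$ in Lemma \ref{markov} and applying Lemma \ref{screen},
\[ \cE(\Db,\nu^0)\geq-\ln\esp\,e^{-\sum\cE_i^W(\varphi)}-o(1)\geq\sum_i\cE_{B_i}-CnK^{9/10}-Cn\delta^{-2}. \]
Write $\nu=(1-2\delta)\nu^0+\delta\nu^1+\delta\nu^2$, where $\nu^1$ has a density with respect to area and $\nu^2$ with respect to length. These measures are positive, with mass at most $C\beta$ and density at most $C\beta/\delta$. Proposition \ref{crude}, at the scales $c(\delta/\beta)^{1/2}$ and $c\delta/\beta$, gives $\cE(\Db,\nu^\tau)\geq\cR(\nu^\tau)-C\beta\ln K$. By concavity,
\[ \cE(\Db,\nu)-\cR(\nu)\geq(1-2\delta)\Big(\sum_i\cE_{B_i}-\cR(\nu^0)\Big)-C\beta K^{-1/10}-C\delta\beta\ln K. \]
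The bracket is $O(\beta\ln K)$ by \eqref{apriori}, so the factor $1-2\delta$ can be dropped.
\end{proof}

\begin{proof}[Proof of Lemma \ref{screen}]
We work in the chart and normalize $y$ to vanish at a point of $B$. On the $\delta/4$-neighborhood of $B^*$, both $|y|$ and $|\nabla y|$ are at most $C[y]/\delta$. Assume first that $[y]\leq K^2$, and let $\cE^X(y)=-\ln\esp e^{-KT_B(X+y)}$.

Let $\chi$ be a cut-off supported in that neighborhood and equal to $1$ on $B^*$, with $|\nabla\chi|\leq C/\delta$. Take $k$ and $\cB$ from Lemma \ref{cell} with $m'=m_{Nr}+\ln K$, and put $f=k-\chi y$. Since $\chi y$ is harmonic on the support of $k$,
\[ \|f\|_\nabla^2=\|k\|_\nabla^2+\|\chi y\|_\nabla^2\leq\|k\|_\nabla^2+C\delta^{-4}[y]^2. \]
On $\cB$ we have $KT_B(X+y+f)=KT_B(X+k)\leq K(m'-\la k,\mu_B\ra)+1$. Lemmas \ref{shift} and \ref{cell} give
\[ \cE^X(y)\leq\cE_B+2K^{4/5}+C\delta^{-4}[y]^2. \]
By Pr\'ekopa's theorem $\cE^X$ is convex, so $(1+t)\cE_B\leq t\cE^X(y)+\cE^X(-ty)$ for $t>0$. Applying the last bound to $-ty$ with $t=c\delta^4$, we obtain
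\[ \cE^X(y)\geq\cE_B-CK^{9/10}-\frac1{8\pi}[y]^2. \]

To pass to $\cE^W$, let $\eps=K^{-1/4}$. Lemma \ref{markov} for a single cell gives
\[ \cE^X(y)\leq\cE^W(y)+K\eps-\ln\prob(\osc_B\varphi\leq\eps)+o(1). \]
The field $\varphi$ is $C/\delta$-Lipschitz in $L^2(\prob)$. Choose $j_0$ with $2^{j_0}$ of order $(\delta\eps)^{-1}$, and ask each of the $O(4^j)$ increments of generation $j$ in a dyadic chaining to be at most $c\eps2^{-|j-j_0|/2}$ in absolute value. By points 1 and 2 of Lemma \ref{corr},
\[ -\ln\prob(\osc_B\varphi\leq\eps)\leq C4^{j_0}\leq CK^{3/4}. \]
This settles the case $[y]\leq K^2$. If $[y]>K^2$, then $\cE^W(y)\geq\cE^W(0)-CK[y]/\delta\geq\cE^W(0)-[y]^2/8\pi$, and we use the case $y=0$.
\end{proof}

\subsection{The barrier in one cell}\label{sect_cell}

The function $k$ will be a truncation of the mean of the field under the tilted law.

\begin{proof}[Proof of Lemma \ref{cell}]
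We work in the chart and write $M=Nr$, $m=m_M$, $\mu=\mu_B$, $T=T_B(X)$ and $Z=X-\la X,\mu\ra$. It is enough to show that every sequence of values of $N$ has a subsequence along which one fixed function $k$ of the chart coordinates works.

\medskip\noindent\textbf{Step 1: the tilted law.} Let $dQ=e^{\cE_B-KT}d\prob$, let $H$ be its relative entropy, and let $v=\esp_Q\xi$. By \eqref{apriori},
\begin{equation}\label{ent}
\tfrac12|v|^2\leq H\leq\ln\esp\Big(\frac{dQ}{d\prob}\Big)^2=2\cE_B-\cE(B,2K\mu)\leq CK\ln K.
\end{equation}
We have $K\esp_QT=\cE_B-H\leq K(m+C)$. The entropy inequality gives $K\esp_Q(m-T)_+\leq H+\ln(1+e^{Km-\cE_B})$. Hence $\esp_Q|T-m|\leq C\ln K$.

\medskip\noindent\textbf{Step 2: a hard constraint.} Let $\cA_u=\{T\leq u\}$ and $v_u=\esp[\xi\,|\,\cA_u]$. The function $p(u)=Ke^{\cE_B-Ku}\prob(\cA_u)$ is the density of $T+\mathbf e/K$ under $Q$, where $\mathbf e$ is an independent standard exponential variable. So its mean $\bar u$ is $m+O(\ln K)$, and $-\int p\ln p\leq\ln(C\ln K)$. By Fubini's theorem, $\int v_u\,p(u)du=v$. Points 3 and 4 of Lemma \ref{corr} and Jensen's inequality give
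\begin{equation}\label{hard}
\begin{split}
\cV(\cA_{\bar u}-v)+\tfrac12|v|^2+K\bar u&\leq\int\big(Ku-\ln\prob(\cA_u)\big)p(u)\,du\\
&=\cE_B+\ln K-\int p\ln p\leq\cE_B+2\ln K.
\end{split}
\end{equation}
Note that $\cA_{\bar u}-v=\{Z+h_N\leq\bar u\text{ on }B\}$, where $h_N=\esp_QZ$.

\medskip\noindent\textbf{Step 3: regularity of the mean.} Let $\varpi_N$ be the law under $Q$ of a measurably chosen point $x^*$ at which $X$ attains its maximum on $B$. Put $q_N=K(\mu-\varpi_N)$. Gaussian integration by parts gives $\esp_QX=C_Nq_N$ and $|v|^2=\la C_Nq_N,q_N\ra$.

Let $\square\subset B$ be a square of side $s\geq M^{-1/2}$ with normalized area $\omega_\square$, and let $t=\frac13\ln(1/s)$. We have $m-m_{Ms}\geq3t$. If $x^*\in\square$, one of the following therefore holds:
\[ T\leq m-t,\qquad\la Z,\omega_\square\ra\geq t,\qquad\sup_\square X-\la X,\omega_\square\ra\geq m_{Ms}+t. \]
The middle variable has variance at most $C+3t$. With Theorem \ref{tight} this gives $\prob(x^*\in\square)\leq Cs^c$. By \eqref{ent} and the Cauchy--Schwarz inequality,
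\begin{equation}\label{frost}
\varpi_N(\square)\leq C(K)\,s^{c/2}.
\end{equation}

Pass to a subsequence along which $q_N$ converges weakly to some $q$ and $m'-\bar u$ converges to some $w_0=O(\ln K)$. After subtracting a constant, which is harmless because $q_N$ has total mass zero, $C_N$ converges to $-\ln|x-y|$ uniformly away from the diagonal. It is also bounded in absolute value by $C+|\ln\max(|x-y|,1/M)|$. By \eqref{frost}, the contribution of a neighborhood of the diagonal is uniformly small. Hence $h_N$ converges uniformly on $B$ to the logarithmic potential $h$ of $q$, normalized by $\la h,\mu\ra=0$. This function is continuous on $\reals^2$, and
\[ \|h\|_\nabla^2=\la h,q\ra=\lim|v|^2\leq CK\ln K. \]

\medskip\noindent\textbf{Step 4: the mean is rarely high.} Cut $B$ into squares $\square$ of side $K^{-2}$. By the entropy inequality and \eqref{apriori},
\[ K\big(\esp_QT-\la h_N,\omega_\square\ra\big)+H\geq\cE(B,K\omega_\square)\geq K(m-C\ln K). \]
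So $\la h,\omega_\square\ra\leq C\ln K$. The Poincar\'e inequality for type 1, or the trace inequality for type 2, gives $\int_\square|h-\la h,\omega_\square\ra|\,d\mu\leq C\mu(\square)\|\nabla h\|_{L^2(\square)}$. Since $\sum\mu(\square)^2\leq K^{-2}$, summing yields
\begin{equation}\label{trunc}
\int(h+w_0-C_1\ln K)_+\,d\mu\leq CK^{-1}\|h\|_\nabla
\end{equation}
for a large enough constant $C_1$.

\medskip\noindent\textbf{Step 5: truncation.} Let $0\leq\chi\leq1$ be supported in the interior of $B^*$ and equal to $1$ at distance at least $K^{-1/4}$ from $\partial B^*$, with $|\nabla\chi|\leq CK^{1/4}$. Put
\[ k_0=\chi\cdot\min\big((h+w_0)_+,\,C_1\ln K\big). \]
Then $\|k_0\|_\nabla\leq\|h\|_\nabla+CK^{1/8}\ln K$. By \eqref{trunc}, $K\la k_0,\mu\ra\geq Kw_0-CK^{3/4}\ln K$. Let $k$ be a mollification of $k_0$ with $|k-k_0|\leq1/(2K)$, still supported in the interior of $B^*$. Mollifying does not increase the energy.

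The symmetric event $\cA'=\{|Z|\leq m'\text{ on }B\}$ has probability at least $1/2$ by Theorem \ref{tight}. On $\cA'\cap(\cA_{\bar u}-v)$ we have both $Z\leq m'$ and $Z+h+w_0\leq m'+o(1)$ on $B$. Hence $Z+(h+w_0)_+\leq m'+o(1)$, and $\cB$ holds. By Lemma \ref{corr}, $\cV(\cB)\leq\cV(\cA_{\bar u}-v)+\ln2$. Collecting these estimates,
\[ \cV(\cB)+\tfrac12\|k\|_\nabla^2+K(m'-\la k,\mu\ra)\leq\cV(\cA_{\bar u}-v)+\tfrac12|v|^2+K\bar u+CK^{3/4}\ln K, \]
and \eqref{hard} concludes the proof.
\end{proof}

\section{The covariance function}\label{sect_cov}

We now check the standing hypotheses for the CGFF.

\begin{prop}\label{cgff}
The field $X=\sqrt{2\pi}\,\phi_L$, with $N=\sqrt L$, satisfies (H1)--(H3). The laws $\Lambda_\tau$ do not depend on the surface.
\end{prop}

Let $E_t(x,y)=\sum_{0<\lambda_n\leq t}\psi_n(x)\psi_n(y)$. We use three standard facts, valid for $t\geq1$ uniformly on compact subsets of the interior of $\Sigma$.
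\begin{itemize}
\item[(a)] $|E_t(x,y)|\leq Ct^{3/4}d(x,y)^{-1/2}$.
\item[(b)] $E_t(x,y)/t-J_1(s)/(2\pi s)\to0$ as $t\to\infty$, uniformly for bounded $s=\sqrt t\,d(x,y)$. Here $J_1$ is the Bessel function.
\item[(c)] $\sum_{\lambda_n\leq t}|\nabla^j\psi_n(x)|^2\leq Ct^{1+j}$ for $j=0,1,2$.
\end{itemize}
Facts (a) and (b) follow from Theorem 5.1 of \cite{hor}; the stationary phase argument for (a) is in section 4 of \cite{riv}. For (c) see section 17.5 of \cite{horbook}. We also use the following case of Theorems 1.3 and 1.4 of \cite{drz}.

\begin{thm}[Ding, Roy, Zeitouni]\label{drzthm}
Let $Y_n$ be centered gaussian fields on $\{0,\dots,n-1\}^2$ with covariance $\ln n-\ln_+|u-v|+O(1)$, uniformly. Assume that for $x\neq y$ in $(0,1)^2$ and bounded $u,v$,
\[ \Cov(Y_n(nx+u),Y_n(nx+v))-\ln n\to g_0(x)+g_1(u,v),\qquad\Cov(Y_n(nx),Y_n(ny))\to g_2(x,y), \]
locally uniformly, with $g_0$ and $g_2$ continuous. Then $\max Y_n-m_n$ converges in law.
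\end{thm}

\begin{proof}[Proof of Proposition \ref{cgff}]
Summation by parts gives, off the diagonal,
\[ G-C_N=2\pi\Big(\int_L^\infty\frac{E_t}{t^2}\,dt-\frac{E_L}L\Big). \]
By (a) this proves (H1) with $\alpha=1/2$. Applying (c) on dyadic blocks, we get
\begin{equation}\label{deriv}
|\nabla_xC_N(x,y)|\leq CN,\qquad\esp|\nabla^jX(x)|^2\leq CN^{2j}\quad(j=1,2).
\end{equation}
With (H1) at distance $1/N$, this gives (H2). By (a), (b) and dominated convergence, there is a universal continuous function $\kappa$ such that
\begin{equation}\label{near}
C_N(x,y)=\ell+(G+\ln d)(x,y)+\kappa(Nd(x,y))+o(1)
\end{equation}
when $Nd(x,y)$ stays in a compact subset of $(0,\infty)$. By \eqref{deriv}, this extends to all bounded values of $Nd(x,y)$.

Take a cell, put $M=Nr$, and consider $Z=X-\la X,\mu_B\ra$ in the chart. Let $P(x)=-\int\ln|x-y|\,d\mu_B(y)$ and $P_2(x,y)=\la P,\mu_B\ra-P(x)-P(y)$. These continuous functions depend only on the type. By (H1) and \eqref{near}, the covariance of $Z$ tends to $-\ln|x-y|+P_2(x,y)$ off the diagonal. For bounded $M|x-y|$ it equals $\ln M+\kappa(M|x-y|)+P_2(x,x)+o(1)$.

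Fix $\eta>0$ and restrict $Z$ to the grid of mesh $1/n$, where $n=\lceil M/\eta\rceil$. The assumptions of Theorem \ref{drzthm} hold, with limits depending only on $\eta$ and the type. They still hold if we interlace our sequence with one coming from a fixed family of cells of the flat torus, in which every large $n$ occurs. So the maximum on the grid, minus $m_M$, converges in law to a limit that depends only on $\eta$ and the type.

It remains to remove the grid. By \eqref{deriv}, Theorem \ref{tight} applies to $Z$ and to the four fields $Z\pm M^{-1}\partial_jZ$. Outside an event of probability $Ce^{-ct}$, the function $w=m_M+t-Z$ therefore satisfies $|\nabla w|\leq\sqrt2Mw$ and $\min w\leq2t$. By Gr\"onwall's lemma, the maximum of $Z$ on the grid is then within $2t(e^{2\eta}-1)$ of $\sup Z=T_B(X)$. Letting $\eta\to0$ and then $t\to\infty$ proves (H3).
\end{proof}

\section{Surfaces with boundary and the discrete field}\label{sect_bd}

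We turn to Theorem \ref{bdthm}. By section \ref{sect_eq}, $\beta\mu_D$ has the form \eqref{nu} with $\rho=0$, and $G\mu_D=\pi/\capa(D)$ on $\Db$. The proof of Theorem \ref{mainthm} thus applies with $\theta=0$ to any field satisfying (H1)--(H3). For the Dirichlet CGFF, facts (a)--(c) hold on $O$, so the proof of Proposition \ref{cgff} is unchanged and gives the same $\Lambda_2$. This settles the first case.

In the second case, normalize the DGFF so that its covariance is $\frac\pi2$ times the Green function of simple random walk. Let $X$ be its bilinear interpolation, viewed as a function on $U$.

\medskip\noindent\textbf{Hypotheses (H1) and (H2).} Let $x\neq y$ be points of $N^{-1}\ints^2$ near $O$, and let $z$ be the exit point from $U$ of the walk started at $x$. The expansion of the potential kernel \cite[sections 4.4 and 4.6]{ll} gives
\[ C_N(x,y)=\esp\ln|z-y|-\ln|x-y|+O((N|x-y|)^{-2}). \]
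On the other hand $G(x,y)=H_y(x)-\ln|x-y|$, where $H_y$ is the harmonic extension of $\ln|\cdot-y|$ from $\partial U$. This function is H\"older continuous on $\overline U$. At distance at least $N^{-1/4}$ from $\partial U$, its expected increment in one step is $O(N^{-3+3/4})$. The walk leaves that region after $O(N^2)$ steps on average. By the exterior cone condition, it then exits $U$ within distance $N^{-1/8}$ with probability $1-O(N^{-c})$. Hence $\esp\ln|z-y|=H_y(x)+O(N^{-c})$. The same representation gives $C_N(x,x)=\ell+O(1)$, and increments along edges have bounded variance. So (H1) and (H2) hold after interpolation.

\medskip\noindent\textbf{Hypothesis (H3).} Take a cell and put $M=Nr$. For fixed $R$, the Gibbs--Markov property writes $X=X^R+\varphi^R$, where $X^R$ is a DGFF in a lattice disk of radius $RM$ centered at the corner of the cell. Discrete gradient estimates and Dudley's bound give $\esp\osc_B\varphi^R\leq C/R$. It therefore suffices to show that $T_B(X^R)-m_M$ has a limit law depending only on $R$ and the type. Along a subsequence, the rescaled cell converges to a rotated unit square $B_\infty$.

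By Theorems 2.1 and 2.5 of \cite{bl}, the rescaled positions and the heights above $m_M$ of the extreme local maxima of $X^R$ converge to a Poisson process with random intensity $\mathcal Z(dx)e^{-2t}dt$. The measure $\mathcal Z$ a.s.\ does not charge a given null set, and its law is rotation invariant. Near-maxima cluster around local maxima \cite{dz}, so for continuous $y$,
\[ \prob\big(\sup_B(X^R+y)\leq m_M+t\big)\longrightarrow\esp\exp\Big(-\frac12\int_{B_\infty}e^{2(y-t)}\,d\mathcal Z\Big). \]
Let $\zeta=\la X^R,\mu_B\ra$ and $y_N=\Cov(X^R(\cdot),\zeta)$. Then $y_N$ converges uniformly on the cell to the Green potential of the limit of $\mu_B$ in the disk. For each real $s$,
\[ \esp\big[e^{s\zeta};\sup_BX^R\leq m_M+t\big]=e^{s^2\esp\zeta^2/2}\,\prob\big(\sup_B(X^R+sy_N)\leq m_M+t\big). \]
So $(\zeta,\sup_BX^R-m_M)$ converges in law, and the limit does not depend on the rotation. This proves (H3).

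\medskip\noindent\textbf{Conclusion.} Let $\Upsilon_N$ be a diffeomorphism, $O(1/N)$-close to the identity in $C^\infty$, which maps $\Db$ to points of $D$ at distance more than $2/N$ from $\partial D$. Then
\[ \{X>0\text{ on }\Db\}\subset\Omega^+\subset\{X\circ\Upsilon_N>0\text{ on }\Db\}. \]
The field $X\circ\Upsilon_N$ satisfies (H1)--(H3) with the same laws $\Lambda_\tau$. The two outer events thus have the same expansion, and Theorem \ref{bdthm} follows. \qed

\section{Appendix}

\subsection{A correlation inequality}

For symmetric sets, the first point of Lemma \ref{corr} is Royen's gaussian correlation inequality \cite{royen}. For sets with barycenter zero it gives the extension due to Nakamura and Tsuji \cite{nt}. We need a form that can be iterated, so we include a proof.

\begin{proof}[Proof of Lemma \ref{corr}]
Point 2 follows from $\cosh\geq1$, and point 4 from Pr\'ekopa's theorem and Fatou's lemma. For point 3, Jensen's inequality gives, for every $a$,
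\[ \esp\big[\mathbf 1_{\cA-v}\,e^{a\cdot\xi}\big]=e^{|v|^2/2}\,\esp\big[\mathbf 1_\cA\,e^{(a+v)\cdot(\xi-v)}\big]\geq e^{|v|^2/2}\,\prob(\cA). \]

We now prove point 1. For $F$ convex and Lipschitz on $\reals^J$ and $0<t\leq1$, let
\[ U(t,x)=-\ln\esp\,e^{-F(x+\sqrt t\,\xi)},\qquad V_F(t,x)=\sup_y\Big(U(t,y)-\frac{|y-x|^2}{2t}\Big). \]
Then $|V_F(t,\cdot)-F|\leq C(F,J)\sqrt t$, and $V_F(1,0)=\sup_a-\ln\esp e^{-F(\xi)+a\cdot\xi}$. The function $U$ is smooth, Lipschitz in $x$, and solves $\partial_tU=\frac12\tr\nabla^2U-\frac12|\nabla U|^2$. We have $\nabla^2U\geq0$ by Pr\'ekopa's theorem. We also have $\nabla^2U<t^{-1}$, because $t^{-1}-\nabla^2U$ is a positive multiple of a non-degenerate covariance matrix.

The supremum is therefore attained at a unique point $y$, which depends smoothly on $(t,x)$ and satisfies $y-x=t\nabla U(t,y)$. With $P=\nabla^2U(t,y)$, differentiation gives $\nabla^2V_F=P(1-tP)^{-1}\geq0$ and $\partial_tV_F=\frac12\tr P$. In other words,
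\[ \partial_tV_F=\tfrac12\Psi_t(\nabla^2V_F),\qquad\Psi_t(M)=\tr\big(M(1+tM)^{-1}\big). \]
On non-negative matrices $\Psi_t$ is non-decreasing and at most the trace. It is also subadditive, since
\[ \Psi_t(M_1+M_2)=\sum_{i=1,2}\tr\big(M_i(1+tM_1+tM_2)^{-1}\big)\leq\Psi_t(M_1)+\Psi_t(M_2). \]

Let $w=V_{F_1+F_2}-V_{F_1}-V_{F_2}$ and $\eps>0$. If $w-\eps|x|^2-2J\eps t$ is positive somewhere, it attains its maximum at a point with $t>0$. At that point $\partial_tw\geq2J\eps$ and $\nabla^2V_{F_1+F_2}\leq\nabla^2V_{F_1}+\nabla^2V_{F_2}+2\eps$. The equation turns the second inequality into $\partial_tw\leq J\eps$, a contradiction. Hence $w\leq0$.

Take $F_i=p\,\mathrm{dist}(\cdot,\cA_i)$. For every $a$ we obtain
\[ -\ln\esp\,e^{-F_1-F_2+a\cdot\xi}\leq V_{F_1}(1,0)+V_{F_2}(1,0)\leq\cV(\cA_1)+\cV(\cA_2), \]
and we let $p\to\infty$.
\end{proof}

\subsection{The equilibrium measure}\label{sect_eq}

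Suppose that $\Sigma$ is closed. The following construction is the one in the appendix of \cite{riv}. Extend the function $u$ of the introduction by zero on $D$, and let $\bar u$ be its mean. By the maximum principle and Hopf's lemma, $u<0$ outside $\Db$ and $\sigma_D>0$. Green's formula gives $\Delta u=\mu_D-|\Sigma|^{-1}dV$. So $\mu_D$ is a probability measure, $G\mu_D=2\pi(u-\bar u)$, and $\int|\nabla u|^2=|\bar u|$.

If $h$ has mean zero and $h\geq1$ on $D$, then $1\leq\la h,\mu_D\ra=\int\nabla h\cdot\nabla u$. By the Cauchy--Schwarz inequality, $\int|\nabla h|^2\geq1/|\bar u|$. Equality holds for $(u-\bar u)/|\bar u|$, which can be approximated by smooth competitors. Thus $\capa(D)=1/(2|\bar u|)$, and $G\mu_D=\pi/\capa(D)$ on $\Db$.

Suppose now that $\Sigma$ has a boundary, and let $h$ be the potential defined before Theorem \ref{bdthm}. Then $\Delta h=|\nabla h|\,ds$ on $\partial D$, and this measure has mass $\int|\nabla h|^2=2\capa(D)$. So again $G\mu_D=\pi/\capa(D)$ on $\Db$. By Hopf's lemma, $\sigma_D$ is positive on the components of $\partial D$ that can be joined to $\partial\Sigma$ outside $\Db$. It vanishes on the others.

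\end{document}
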